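\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\row}{row}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}
\title[Flows and short fundamental circuits]{Flows and short fundamental circuits in minor-closed classes of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the minor-closed classes of binary matroids in which the minimum cut of a single-commodity flow problem is bounded by a function of the maximum flow. They are the classes that omit a cographic matroid, and the function can always be taken to be a polynomial. This follows from a theorem about bases: a matroid with no long line minor and no large clique minor has a random basis in which the stretch of each element has a bounded moment of fixed positive order. No connectivity assumption or structural hypothesis is needed.
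\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}

Seymour's conjectures \cite{s77,s81} on when maximum flow equals minimum cut in a binary matroid are a principal reason for studying even-cycle and even-cut matroids (see \cite{p11}). Grace and van Zwam \cite{gvz19} described the highly connected members of these two classes by a few excluded minors, assuming a structural hypothesis of Geelen, Gerards, and Whittle \cite{ggw15}. In \cite{gvz17}, they applied that hypothesis to the $1$-flowing conjecture. We will consider the rough form of the flow problem for an arbitrary minor-closed class: when is the minimum cut bounded by a function of the maximum flow? We will answer this question for all minor-closed classes of binary matroids, at every level of connectivity and without the hypothesis.

We refer to Oxley \cite{o11} for matroid terminology. A \emph{port} is a pair $(N,\Omega)$, where $N$ is a matroid and $\Omega$ is an element that is neither a loop nor a coloop. We regard $N\backslash\Omega$ as the \emph{network} and $\Omega$ as the demand. A \emph{path} is a set $C-\Omega$, where $C$ is a circuit containing $\Omega$, and a \emph{cut} is a set $D-\Omega$, where $D$ is a cocircuit containing $\Omega$. Let $u$ assign a nonnegative \emph{capacity} to each element of the network. A \emph{flow} assigns nonnegative real weights to the paths so that the paths containing any element $e$ have total weight at most $u(e)$. We write $\nu^*$ for the largest total weight of a flow and $\tau$ for the least capacity of a cut. Always $\nu^*\leq\tau$. If $N$ is binary and the network is graphic, then the paths are the minimal $T$-joins of a graph, and $\nu^*=\tau$ by a theorem of Edmonds and Johnson \cite{ej73}.

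The next three theorems are proved in Section \ref{sec:flows}.

\begin{theorem}
\label{dichotomy}
The following are equivalent for a minor-closed class $\mathcal M$ of binary matroids.
\begin{enumerate}
\item Some cographic matroid is not in $\mathcal M$.
\item There are constants $K$ and $\beta$ such that $\tau\leq K(\nu^*)^\beta$ for every binary port with network in $\mathcal M$ and all integer capacities.
\item For every real number $x$, the value of $\tau$ is bounded over all binary ports with network in $\mathcal M$ and all integer capacities for which $\nu^*\leq x$.
\end{enumerate}
\end{theorem}

The implication from (1) to (2) does not depend on representability. For an integer $t\geq2$, let $\mathcal S_t$ be the class of all matroids with no $U_{2,t+2}$-minor and no $M(K_t)$-minor.

\begin{theorem}
\label{polynomial}
For each $t\geq2$, there are $\alpha,\delta>0$ such that, if $(N,\Omega)$ is a port with $(N\backslash\Omega)^*\in\mathcal S_t$, then $\nu^*\geq\delta\tau^\alpha$ for all integer capacities.
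\end{theorem}

For real capacities, we obtain a bound that holds on both sides of duality.

\begin{theorem}
\label{gap}
For each $t\geq2$, there are $\alpha,\delta>0$ such that, if $(N,\Omega)$ is a port whose network has $n$ elements, and either the network or its dual is in $\mathcal S_t$, then $\nu^*\geq\delta\tau/n^{1-\alpha}$ for all capacities.
\end{theorem}

The two classes in \cite{gvz19} omit, respectively, the cographic matroid $L_{19}$ and the graphic matroid $M(K_6)$. Thus, Theorem \ref{polynomial} applies to every binary network with no $L_{19}$-minor, and Theorem \ref{gap} applies also to every binary network with no $M(K_6)$-minor.

All three theorems come from a structural result, whose statement needs two more definitions. Let $B$ be a basis of a matroid $M$. The \emph{support} $S(e,B)$ of an element $e$ is the unique minimal subset of $B$ that spans $e$. So $S(e,B)=\{e\}$ if $e\in B$, and otherwise $S(e,B)\cup e$ is the fundamental circuit of $e$. Given positive \emph{lengths} $\ell$ on $E(M)$, the \emph{stretch} of $e$ is
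\[
\str_B(e)=\frac{\ell(S(e,B))}{\ell(e)}.
\]
The following is proved in Section \ref{sec:bases}.

\begin{theorem}
\label{stretch}
Let $\mathcal M$ be a minor-closed class of matroids that does not contain every rank-$2$ uniform matroid. The following are equivalent.
\begin{enumerate}
\item Some graphic matroid is not in $\mathcal M$.
\item There are $\alpha,K>0$ such that, for every $M\in\mathcal M$ and all positive lengths, $M$ has a random basis $B$ with $\Ex[\str_B(e)^\alpha]\leq K$ for every element $e$.
\item There is an integer $L$ such that every $M\in\mathcal M$ has a basis $B$ with $|S(e,B)|\leq L$ for at least half of the elements $e$.
\end{enumerate}
\end{theorem}

The closest earlier work is that of Davies, Hatzel, Knauer, McCarty, and Ueckerdt \cite{dhkmu}. They proved that a cosimple $\mathrm{GF}(q)$-representable matroid of large girth has an $M(K_t)$-minor or an $M^*(K_t)$-minor. Their key observation, which we also use, is that a linear bound on the density of all minors allows Haussler's packing lemma \cite{h95} to be applied to fundamental circuits. They find one short circuit. For flows this does not suffice, because that circuit may have nothing to do with the demand. Theorem \ref{stretch} makes most fundamental circuits of a single basis short, with respect to any lengths and weights.

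Several other ideas come from graphs. The notion of stretch, the treatment of one length scale at a time, and the use of the minimax theorem are from Alon, Karp, Peleg, and West \cite{akpw}. Moments of stretch of order less than one were studied in \cite{cmppx}. The repeated contraction of a heavy forest in a sparse minor appears in \cite{chw08}. Theorem \ref{stretch} can be viewed as a matroid counterpart of the decompositions of minor-free graphs due to Klein, Plotkin, and Rao \cite{kpr}. These graph arguments work with clusters of vertices. In their place, we use parallel classes in a random contraction.

Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:obstructions}, we construct the examples showing that the conditions in our theorems are necessary. Section \ref{sec:technical} contains two counting lemmas, which are used in Section \ref{sec:bases} to build the basis. Section \ref{sec:flows} treats flows, and Section \ref{sec:variations} gives consequences for odd circuits and quantum codes.

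We do not prove Seymour's conjectures, which concern exact equality. Our flows are fractional, and our exponents are small and are not optimized. However, the examples in Section \ref{sec:obstructions} show that $\alpha$ cannot be $1$ in Theorems \ref{polynomial} and \ref{gap}, and that in Theorem \ref{polynomial} it must tend to $0$ as $t$ grows. We leave open whether Theorem \ref{gap} extends to proper minor-closed classes of binary matroids that contain all graphic and all cographic matroids.

Throughout, we write $f(X)=\sum_{e\in X}f(e)$ for a real function $f$, and we often omit the braces from a one-element set. A \emph{point} of $M$ is a parallel class of non-loop elements, and $\varepsilon(M)$ is the number of points.

\section{Sparse Matroids and Ports}
\label{sec:prelim}

Let $c$ be a positive integer. A matroid is \emph{$c$-sparse} if each of its minors $M'$ satisfies $\varepsilon(M')\leq c\,r(M')$. The excluded minors enter our proofs only through the next theorem. An explicit value for $c$ is given by Nelson, Norin, and Rivera Omana \cite{nnr}.

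\begin{theorem}[Geelen and Whittle \cite{gw03}]
\label{gw}
For each $t\geq2$, there is an integer $c$ such that every matroid in $\mathcal S_t$ is $c$-sparse.
\end{theorem}

\begin{theorem}[Edmonds \cite{e65}]
\label{edmonds}
If $|X|\leq c\,r(X)$ for every set $X$ of elements of a matroid, then its ground set can be partitioned into $c$ independent sets, some of which may be empty.
\end{theorem}

\begin{lemma}
\label{projection}
If $N\backslash\Omega$ is $c$-sparse, then $N/\Omega$ is $2c$-sparse.
\end{lemma}

\begin{proof}
Every minor of $N/\Omega$ has the form $N'/\Omega$, where $N'$ is a minor of $N$ and $N'\backslash\Omega$ is a minor of $N\backslash\Omega$. We have
\[
\varepsilon(N'/\Omega)\leq\varepsilon(N'\backslash\Omega)\leq c\,(r(N'/\Omega)+1).
\]
This is at most $2c\,r(N'/\Omega)$ unless $N'/\Omega$ has rank zero, in which case it has no points.
\end{proof}

We will use some standard facts about ports. The cuts of $(N,\Omega)$ are the minimal sets that meet every path. Passing to $(N^*,\Omega)$ interchanges paths and cuts. If $Z$ is a set of elements of the network with $u(Z)<\tau$, then $(N\backslash Z,\Omega)$ is a port, its paths are the paths of $(N,\Omega)$ that avoid $Z$, and each of its cuts has capacity at least $\tau-u(Z)$.

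Let $M$ be the vector matroid of a binary matrix $A$, and let $\Sigma\subseteq E(M)$. A circuit $C$ is \emph{odd} if $|C\cap\Sigma|$ is odd. Let $N_\Sigma$ be the vector matroid of
\[
\begin{bmatrix}A&0\\ \chi_\Sigma&1\end{bmatrix},
\]
where $\chi_\Sigma$ is the characteristic vector of $\Sigma$ and the last column is labeled $\Omega$. Then $N_\Sigma/\Omega=M$. If $M$ has an odd circuit, then $(N_\Sigma,\Omega)$ is a port. Its paths are the odd circuits of $M$, and each of its cuts has the form $\Sigma\triangle D$, where $\chi_D$ is in the row space of $A$.

\section{Obstructions}
\label{sec:obstructions}

By a theorem of Erd\H{o}s and Sachs \cite{es63}, for every integer $g\geq3$ there is a connected $12$-regular graph $G_g$ of girth at least $g$. It has six times as many edges as vertices.

\begin{lemma}
\label{girthport}
For every $g\geq3$, there is a binary port with a cographic network in which every cut has at least $g$ elements and every path contains more than a quarter of the elements of the network. In particular, $\tau\geq g$ and $\nu^*<4$ for unit capacities.
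\end{lemma}

\begin{proof}
Let $m=|E(G_g)|$. The graph has at most $2^{m/6}$ edge cuts. By the entropy bound, at most $2^{0.82m}$ sets of edges have size at most $m/4$. Since $0.82+1/6<1$, there is a set $\Sigma$ of edges such that $|\Sigma\triangle D|>m/4$ for every edge cut $D$, including the empty one. In particular, $\Sigma$ is not an edge cut, so there is an odd circuit.

Form $N_\Sigma$ from $M(G_g)$, and consider $(N_\Sigma^*,\Omega)$. Its network is $M^*(G_g)$. Its cuts are cycles of $G_g$, and its paths have the form $\Sigma\triangle D$. The bound on $\nu^*$ follows by summing the capacity constraints.
\end{proof}

The next construction is the usual composition of clutters. It shows that a polynomial loss cannot be avoided.

\begin{lemma}
\label{composition}
Let $(N,\Omega)$ be a binary port with no loops or coloops whose network has $n\geq2$ elements. Suppose that every path has at least $p$ elements and every cut has at least $s$ elements. Then, for each $h\geq1$, there is a binary port $(N_h,\Omega)$ whose network has $n^h$ elements such that
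\begin{enumerate}
\item $\tau\geq s^h$ and $\nu^*\leq(n/p)^h$ for unit capacities, and
\item every $3$-connected minor of $N_h$ with at least four elements is isomorphic to a minor of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_1=N$. To obtain $N_h$ from $N$, take a $2$-sum at each element $e\neq\Omega$ with a copy of $N_{h-1}$, identifying $e$ with the demand of that copy. A path of $N_h$ arises from a path of $N$ by replacing each element with a path of its copy. Since $2$-sums commute with duality, the same is true of cuts. So paths have at least $p^h$ elements and cuts have at least $s^h$ elements, which gives (1). Statement (2) is a standard property of $2$-sums.
\end{proof}

Apply this to $N=\mathrm{AG}(3,2)$, for which $n=7$ and $p=s=3$. The resulting matroids have neither $M(K_5)$ nor $M^*(K_5)$ as a minor, and yet $\tau\geq(\nu^*)^{1.29}$ and $\tau/\nu^*\geq(7^h)^{0.12}$. If we start instead with the port in Lemma \ref{girthport}, then the resulting matroids omit $M^*(K_t)$ for some $t$ depending only on $g$, while $\tau\geq g^h$ and $\nu^*\leq4^h$. For that value of $t$, the exponent in Theorem \ref{polynomial} is at most $\log4/\log g$.

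\section{Some Technical Lemmas: Contracting One Element}
\label{sec:technical}

In this section, we bound the number of points that merge when a single element of an independent set is contracted. The first lemma is a form, for arbitrary matroids, of the density bound for one-inclusion graphs due to Haussler, Littlestone, and Warmuth \cite{hlw}. The second plays the role of the variance bound in \cite{h95}.

Fix a positive integer $c$. Let $k$ be the least positive integer with $2^k>c(k+1)$, and let $d=8(2c)^k$. A point of $M$ that is disjoint from $\cl(X)$ is contained in a unique point of $M/X$, which we call its \emph{image}. If $V$ is a set of such points, then $V/X$ denotes the set of their images.

\begin{lemma}
\label{merging}
Let $I$ be an independent set in a $c$-sparse matroid $M$, and let $V$ be a set of points of $M$ that are disjoint from $\cl(I)$. Then
\[
\sum_{a\in I}\bigl(|V|-|V/a|\bigr)\leq(2c)^k|V|.
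\]
\end{lemma}

\begin{proof}
Call such a triple $(M,I,V)$ \emph{$j$-thin} if, for all disjoint sets $X,J\subseteq I$ with $|J|\leq j$, each member of $V/(X\cup J)$ is the image of fewer than $2^j$ members of $V/X$. Points of $M/X$ with a common image in $M/(X\cup J)$ lie in a set of rank at most $|J|+1$. Hence, every triple is $k$-thin.

Let $d_0=0$ and $d_j=1+2cd_{j-1}$, so that $d_k\leq(2c)^k$. We show by induction on $|I|$, for all $j$ at once, that the sum in the lemma is at most $d_j|V|$ for every $j$-thin triple. If $j=0$, then $V$ is empty. So we may assume that $j\geq1$ and that $I$ has an element $a$. We will use the following observation twice.
\begin{itemize}
\item[($*$)] If distinct members $v,v'$ of $V$ have the same image in $M/a$, then they have distinct images in $M/X$ for every $X\subseteq I-a$.
\end{itemize}
Indeed, $v\cup v'$ spans the same line as $v\cup a$. This line has rank two in $M/X$ because $I$ is independent and does not span $v$.

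Let $U=V/a$, and let $W$ consist of the members of $U$ that are images of at least two members of $V$. Clearly, $(M/a,I-a,U)$ is $j$-thin. By ($*$), for $X\subseteq I-a$, each member of $W/X$ is the image of at least two members of $V/X$. Therefore, if a pair $(X,J)$ showed that $(M/a,I-a,W)$ is not $(j-1)$-thin, then $(X,J\cup a)$ would show that $(M,I,V)$ is not $j$-thin. So $(M/a,I-a,W)$ is $(j-1)$-thin.

We claim that, for each $b\in I-a$,
\begin{equation}
\label{eq:plane}
|V|-|V/b|\leq\bigl(|U|-|U/b|\bigr)+2c\bigl(|W|-|W/b|\bigr).
\end{equation}
We compare the contributions of each $p\in V/\{a,b\}$ to the two sides. Let $u_1,\dots,u_m$ be the members of $U$ with image $p$. Let $n_i$ be the number of members of $V$ with image $u_i$, ordered so that $n_1\geq\dots\geq n_m$. A line of $M$ has at most $2c$ points, so $n_i\leq2c$. By ($*$), the $n_1$ members of $V$ with image $u_1$ have distinct images in $M/b$. Thus, the contribution of $p$ to the left side is at most
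\[
n_2+\dots+n_m\leq(m-1)+2c\,|\{i\geq2:n_i\geq2\}|.
\]
The last expression is exactly the contribution of $p$ to the right side. This proves \eqref{eq:plane}.

Now sum \eqref{eq:plane} over $b$, apply the induction hypothesis twice, and use $|W|\leq|V|-|U|$. This gives
\begin{align*}
\sum_{b\in I}\bigl(|V|-|V/b|\bigr)
&\leq(|V|-|U|)+d_j|U|+2cd_{j-1}|W|\\
&\leq d_j|U|+(1+2cd_{j-1})(|V|-|U|)=d_j|V|.\qedhere
\end{align*}
\end{proof}

Let $w$ assign positive weights to the elements of $M$. For a non-loop element $a$, define
\[
\Delta_a(M)=\sum_P\frac1{w(P)}\sum_{(e,f)}w(e)w(f).
\]
Here $P$ ranges over the points of $M/a$, and $(e,f)$ ranges over the ordered pairs of elements of $P$ that lie in different points of $M$.

\begin{lemma}
\label{variance}
Let $I$ be a basis of a $c$-sparse matroid $M$, and let $H$ be the set of non-loop elements of $M$. Then $\sum_{a\in I}\Delta_a(M)\leq d\,w(H)$.
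\end{lemma}

\begin{proof}
Let $a\in I$, and let $P$ be a point of $M/a$. Then $P$ is a union of points of $M$. Let $\mu$ be the largest weight of one of them, and put $x(a,P)=w(P)-\mu$. The contribution of $P$ to $\Delta_a(M)$ is at most
\[
\frac{w(P)^2-\mu^2}{w(P)}\leq2x(a,P).
\]
It therefore suffices to show that $\sum_{a,P}x(a,P)\leq4(2c)^kw(H)$.

Choose $I'\subseteq I$ by including each element independently with probability $1/2$. Call $(a,P)$ \emph{good} if $a\in I'$ and $P$ is disjoint from $\cl(I')$. The elements of $P$ have a common nonempty support in the basis $I-a$ of $M/a$. Let $b$ belong to this support. If $a\in I'$ and $b\notin I'$, then $(a,P)$ is good. So each pair is good with probability at least $1/4$.

Fix $I'$. For $y>0$, let $V_y$ be the set of points of $M$ that are disjoint from $\cl(I')$ and have weight at least $y$. By Lemma \ref{merging},
\begin{align*}
\sum_{(a,P)\text{ good}}x(a,P)
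&=\int_0^\infty\sum_{a\in I'}\bigl(|V_y|-|V_y/a|\bigr)\,dy\\
&\leq(2c)^k\int_0^\infty|V_y|\,dy\leq(2c)^kw(H).
\end{align*}
Taking expectations completes the proof.
\end{proof}

\section{Short Fundamental Circuits}
\label{sec:bases}

We keep the constants $c$ and $d$ from Section \ref{sec:technical}, and we put
\[
\lambda=2c(d+2),\qquad\theta=1+\frac1{4c},\qquad\alpha(c)=\frac{\log\theta}{\log\lambda}.
\]
Note that $0<\alpha(c)<1$. For a basis $B$, an element $e$, and a number $L>0$, let
\[
\varphi(e,B,L)=\min\{1,\ \ell(S(e,B))/L\}.
\]

The next lemma carries out one step of the construction. We contract all but a small random part of the current basis. By Lemma \ref{variance}, elements that become parallel typically lie in a short circuit together. Since the contraction is sparse, a new basis for it can meet the parallel classes of a fixed proportion of the weight.

\begin{lemma}
\label{step}
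Let $M$ be a $c$-sparse matroid with positive weights $w$ and positive lengths $\ell$, and suppose that every length is at most $L$. For every basis $B$, there is a random basis $B'$ such that
\begin{enumerate}
\item $\Pr[S(e,B')\neq S(e,B)]\leq\varphi(e,B,L)$ for every element $e$, and
\item $\displaystyle\Ex\sum_ew(e)\varphi(e,B',\lambda L)\leq\Bigl(1-\frac1{2c}\Bigr)\sum_ew(e)\varphi(e,B,L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Phi=\sum_ew(e)\varphi(e,B,L)$. For $R\subseteq B$, let $M_R=M/(B-R)$. Then $R$ is a basis of $M_R$. Choose $R$ by including each $a\in B$ independently with probability $\ell(a)/L$. Let $H$ be the set of elements $e$ for which $S(e,B)$ meets $R$. Thus, $H$ is the set of non-loop elements of $M_R$. By the union bound,
\begin{equation}
\label{eq:hit}
\Pr[e\in H]\leq\varphi(e,B,L),\qquad\text{and so}\qquad\Ex\,w(H)\leq\Phi.
\end{equation}

By Theorem \ref{edmonds}, the points of $M_R$ can be partitioned into $c$ independent sets. Choose one of these sets uniformly at random, and extend it to a basis $\mathcal B$ of the simplification of $M_R$. Given $R$, each point belongs to $\mathcal B$ with probability at least $1/c$. Independently, choose an element $f_P$ from each point $P$ of $M_R$, taking $f$ with probability $w(f)/w(P)$. Then
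\[
B'=(B-R)\cup\{f_P:P\in\mathcal B\}
\]
is a basis of $M$. If $e\notin H$, then $S(e,B)\subseteq B-R$, so $S(e,B')=S(e,B)$. With \eqref{eq:hit}, this proves (1).

For elements $e$ and $f$ in the same point of $M_R$, let $D(e,f)$ be the set of all $a\in B-R$ such that $e$ and $f$ lie in different points of $M_{R\cup a}$. Equivalently, $a\in D(e,f)$ if and only if $(B-R-a)\cup f$ does not span $e$. Hence,
\begin{equation}
\label{eq:support}
S(e,B')=D(e,f_P)\cup f_P\qquad\text{whenever }e\in P\in\mathcal B.
\end{equation}
Let
\[
T=\sum_P\sum_{e\in P}w(e)\,\ell(D(e,f_P)),
\]
where $P$ ranges over all points of $M_R$. Since $M_{R\cup a}/a=M_R$ for $a\in B-R$, the definition of $\Delta_a$ gives
\[
\Ex[T\mid R]=\sum_{a\in B-R}\ell(a)\,\Delta_a(M_{R\cup a}).
\]
The random variable $\Delta_a(M_{R\cup a})$ is independent of the event $a\in R$, and $\ell(a)=L\Pr[a\in R]$. Therefore, by Lemma \ref{variance} and \eqref{eq:hit},
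\begin{equation}
\label{eq:T}
\Ex\,T\leq\sum_{a\in B}\ell(a)\,\Ex\,\Delta_a(M_{R\cup a})
=L\,\Ex\sum_{a\in R}\Delta_a(M_R)\leq Ld\,\Phi.
\end{equation}

To prove (2), we divide the elements into three kinds.

First, consider the elements outside $H$. Put $x=\ell(S(e,B))/L$. Then $\Pr[e\notin H]\leq\exp(-x)$, and on this event $\varphi(e,B',\lambda L)\leq x/\lambda$. Since $x\exp(-x)\leq\min\{1,x\}$, these elements contribute at most $\Phi/\lambda$ to the expectation in (2).

Second, consider the elements of $H$ whose points are not in $\mathcal B$. Since $\varphi\leq1$, they contribute at most $(1-1/c)\,\Ex\,w(H)\leq(1-1/c)\Phi$.

Finally, consider the elements whose points are in $\mathcal B$. By \eqref{eq:support}, \eqref{eq:T}, and the inequality $\ell(f_P)\leq L$, they contribute at most
\[
\frac{L\,\Ex\,w(H)+\Ex\,T}{\lambda L}\leq\frac{d+1}{\lambda}\,\Phi.
\]
The total is at most $\bigl(1-\frac1c+\frac{d+2}{\lambda}\bigr)\Phi=\bigl(1-\frac1{2c}\bigr)\Phi$.
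\end{proof}

\begin{theorem}
\label{explicit}
Let $M$ be a $c$-sparse matroid with positive lengths $\ell$, and let $\alpha=\alpha(c)$. Then $M$ has a random basis $B$ such that $\Ex[\str_B(e)^\alpha]\leq64c^2$ for every element $e$.
\end{theorem}

\begin{proof}
Let $E=E(M)$. By the minimax theorem, it suffices to show that, for all nonnegative weights $w$, some basis $B$ satisfies
\begin{equation}
\label{eq:goal}
\sum_ew(e)\str_B(e)^\alpha\leq64c^2\,w(E).
\end{equation}
There are finitely many bases, so by continuity we may assume that $w$ is positive. By scaling, we may assume that the least length is $1$.

For $j\geq0$, let $E_j=\{e:\ell(e)\leq\lambda^j\}$. Let $j(e)$ be the least $j$ with $e\in E_j$, so that $\lambda^{j(e)}\leq\lambda\ell(e)$. Choose $J$ with $\lambda^J\geq\ell(E)$. We construct random bases $B_j$ of $M|E_j$ for $0\leq j\leq J$. Let $B_0$ be arbitrary. Given $B_j$, apply Lemma \ref{step} to $M|E_j$, with $L=\lambda^j$ and with weights
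\[
w_j(e)=\theta^{\,j-j(e)}w(e).
\]
Extend the resulting basis to a basis $B_{j+1}$ of $M|E_{j+1}$. The extension does not change the support of any element of $E_j$. Let $B=B_J$.

For $e\in E_j$, put $q_j(e)=\Ex\,\varphi(e,B_j,\lambda^j)$, and let $Q_j=\sum_{e\in E_j}w_j(e)q_j(e)$. Then $Q_0\leq w(E_0)$. Since $\theta(1-\frac1{2c})\leq1-\frac1{4c}$, Lemma \ref{step}(2) gives
\[
Q_{j+1}\leq\Bigl(1-\frac1{4c}\Bigr)Q_j+w(E_{j+1}-E_j).
\]
It follows that
\begin{equation}
\label{eq:total}
\sum_{j=0}^JQ_j\leq4c\,w(E).
\end{equation}

Fix an element $e$, let $\sigma=\ell(S(e,B))$, and let $j(e)\leq j\leq J$. If $\sigma>\lambda^j$, then either $\ell(S(e,B_j))>\lambda^j$, or the support of $e$ changes between $B_i$ and $B_{i+1}$ for some $i\geq j$. The first event has probability at most $q_j(e)$. By Lemma \ref{step}(1), a change at step $i$ has probability at most $q_i(e)$. Hence,
\[
\Pr[\sigma>\lambda^j]\leq2\sum_{i=j}^Jq_i(e).
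\]
We have $\lambda^\alpha=\theta$, $\sigma\leq\lambda^J$, and $\str_B(e)\leq\lambda\sigma/\lambda^{j(e)}$. Also, $\sum_{m=0}^s\theta^m\leq(4c+1)\theta^s$ for every $s\geq0$. Therefore,
\begin{align*}
\Ex[\str_B(e)^\alpha]
&\leq\theta\Bigl(1+\sum_{j=j(e)}^J\theta^{\,j+1-j(e)}\Pr[\sigma>\lambda^j]\Bigr)\\
&\leq\theta\Bigl(1+2\theta(4c+1)\sum_{i=j(e)}^J\theta^{\,i-j(e)}q_i(e)\Bigr).
\end{align*}
Multiply by $w(e)$, sum over $e$, and apply \eqref{eq:total}. Since $\theta\leq5/4$ and $4c+1\leq5c$, we obtain
\[
\Ex\sum_ew(e)\str_B(e)^\alpha\leq\tfrac54(1+50c^2)\,w(E)\leq64c^2\,w(E).
\]
So some outcome satisfies \eqref{eq:goal}.
\end{proof}

Since $(1+x)^\alpha\leq1+x^\alpha$ for $x\geq0$, Markov's inequality shows that the random basis in Theorem \ref{explicit} satisfies
\begin{equation}
\label{eq:tail}
\Pr[\ell(S(e,B))+\ell(e)\geq L]\leq65c^2\,(\ell(e)/L)^{\alpha(c)}
\end{equation}
for every element $e$ and every $L>0$.

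\begin{proof}[Proof of Theorem \ref{stretch}]
If (1) holds, then $\mathcal M\subseteq\mathcal S_t$ for some $t$, so (2) follows from Theorems \ref{gw} and \ref{explicit}. If (2) holds, then take unit lengths and choose $L$ with $KL^{-\alpha}\leq1/2$. Each element has support of size at most $L$ with probability at least $1/2$, which gives (3). Finally, for every basis of $M(G_g)$, more than five sixths of the elements are outside the basis, and each of them has support of size at least $g-1$. So (3) implies that $M(G_g)\notin\mathcal M$ for large $g$.
\end{proof}

\section{Flows}
\label{sec:flows}

A basis of the dual of the network determines a path. The next lemma shows that the random basis of Theorem \ref{explicit} yields a path that rarely uses any given element of small capacity.

\begin{lemma}
\label{randompath}
Let $(N,\Omega)$ be a port with positive capacities $u$, and suppose that $(N\backslash\Omega)^*$ is $c$-sparse. Then there is a random path $P$ such that, for every element $e$ of the network,
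\[
\Pr[e\in P]\leq65c^2\,(u(e)/\tau)^{\alpha(c)}.
\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{explicit} to $(N\backslash\Omega)^*=N^*/\Omega$, with $u$ as the lengths, to obtain a random basis $B$. Then $B\cup\Omega$ is a basis of $N^*$. The complement of $\cl_{N^*}(B)$ is a circuit of $N$ containing $\Omega$. Write it as $P\cup\Omega$, where $P$ is a path.

If $e\in P$, then $B$ does not span $e$ in $N^*$. So the fundamental circuit of $e$ in $N^*$ with respect to $B\cup\Omega$ is $S(e,B)\cup\{e,\Omega\}$, where the support is taken in $N^*/\Omega$. Thus, $S(e,B)\cup e$ is a cut of $(N,\Omega)$, and it has capacity at least $\tau$. The result follows from \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polynomial}]
Let $c$ be given by Theorem \ref{gw}, and let $\alpha=\alpha(c)$ and $\delta=1/(65c^2)$. We may assume that $\tau>0$. Deleting the elements of capacity zero changes neither $\tau$ nor $\nu^*$, so we may assume that $u(e)\geq1$ for every $e$. Then $u(e)^\alpha\leq u(e)$, and the random path of Lemma \ref{randompath} satisfies $\delta\tau^\alpha\Pr[e\in P]\leq u(e)$. Its distribution, multiplied by $\delta\tau^\alpha$, is therefore a flow.
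\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
If (1) holds, then $M^*(K_t)\notin\mathcal M$ for some $t\geq2$. Binary matroids have no $U_{2,4}$-minor, so the duals of the members of $\mathcal M$ are in $\mathcal S_t$. Theorem \ref{polynomial} now gives (2). Clearly, (2) implies (3). By Lemma \ref{girthport}, (3) implies (1).
\end{proof}

The second case of the next proof uses Lehman's observation \cite{l79} that width--length inequalities are symmetric in paths and cuts.

\begin{proof}[Proof of Theorem \ref{gap}]
Choose $c$ so that every matroid in $\mathcal S_t$ is $c$-sparse. Let $c'=2c$, $\alpha=\alpha(c')$, and $\delta=1/(130c'^2)$. We may assume that $\tau>0$.

\textit{Case 1:} Suppose that $(N\backslash\Omega)^*$ is $c'$-sparse. This includes the case where the dual of the network is in $\mathcal S_t$. Delete the elements of capacity less than $\tau/(2n)$. Every cut of the resulting port has capacity at least $\tau/2$, and every remaining element satisfies $2u(e)/\tau\geq1/n$. By Lemma \ref{randompath}, there is a random path $P$ on the remaining elements with
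\[
\Pr[e\in P]\leq65c'^2\,(2u(e)/\tau)^\alpha\leq130c'^2\,n^{1-\alpha}u(e)/\tau.
\]
Its distribution, multiplied by $\delta\tau/n^{1-\alpha}$, is a flow.

\textit{Case 2:} Suppose that $N\backslash\Omega\in\mathcal S_t$. By Lemma \ref{projection}, the matroid $(N^*\backslash\Omega)^*=N/\Omega$ is $c'$-sparse. So Case 1 applies to $(N^*,\Omega)$. By linear programming duality, there is a nonnegative function $z$ on the network such that $z(P)\geq1$ for every path $P$ of $(N,\Omega)$ and $\sum_eu(e)z(e)=\nu^*$. Use $z$ as the capacities of $(N^*,\Omega)$. We obtain nonnegative weights $y_D$ on the cuts $D$ of $(N,\Omega)$ such that $\sum_Dy_D\geq\delta/n^{1-\alpha}$ and $\sum_{D\ni e}y_D\leq z(e)$ for every $e$. Hence,
\[
\nu^*=\sum_eu(e)z(e)\geq\sum_Dy_D\,u(D)\geq\delta\tau/n^{1-\alpha}.\qedhere
\]
\end{proof}

\section{Odd Circuits and Quantum Codes}
\label{sec:variations}

Reed \cite{r99} proved that the odd cycles of a graph have the half-integral Erd\H{o}s--P\'osa property, and Guenin \cite{g01} characterized the signed graphs in which the fractional packing and covering numbers of odd cycles agree for all capacities. The first part of the next corollary is a fractional Erd\H{o}s--P\'osa theorem for odd circuits in binary matroids. With $\Sigma=E(M)$, the second part says that a binary matroid with large odd girth and no large clique minor can be made affine by deleting a small proportion of its elements.

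\begin{corollary}
\label{odd}
For each $t\geq2$, there are $\alpha,K>0$ such that the following hold for every binary matroid $M$, every $\Sigma\subseteq E(M)$, and every $g\geq1$.
\begin{enumerate}
\item If $M$ has no $M^*(K_t)$-minor and every set that meets all odd circuits has at least $g$ elements, then the odd circuits have a fractional packing of value at least $g^\alpha/K$ for unit capacities.
\item If $M$ has no $M(K_t)$-minor and every odd circuit has at least $g$ elements, then, for all nonnegative weights $w$, some set of weight at most $Kg^{-\alpha}w(E(M))$ meets all odd circuits.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that there is an odd circuit. Let $N=N_\Sigma$, let $c$ be given by Theorem \ref{gw}, and put $\alpha=\alpha(2c)$ and $K=65(2c)^2$.

In (1), the matroid $N^*\backslash\Omega=M^*$ is $c$-sparse. By Lemma \ref{projection}, $(N\backslash\Omega)^*$ is $2c$-sparse. Lemma \ref{randompath}, with unit capacities, gives a random odd circuit that contains each element with probability at most $Kg^{-\alpha}$. Scaling its distribution gives the packing.

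In (2), the matroid $(N^*\backslash\Omega)^*=M$ is $2c$-sparse. Lemma \ref{randompath}, applied to $(N^*,\Omega)$ with unit capacities, gives a random set that meets all odd circuits and contains each element with probability at most $Kg^{-\alpha}$. Some outcome has at most the expected weight.
\end{proof}

Nelson and van Zwam \cite{nvz15} used the structural hypothesis to show that proper minor-closed classes of binary codes are not asymptotically good. When a clique is omitted, Theorem \ref{explicit} gives an unconditional bound that applies also to quantum codes, including those with a single logical qubit.

A \emph{CSS code} of length $n$ is a pair of binary matrices $H_X$ and $H_Z$, each with $n$ columns, such that $H_XH_Z^T=0$. Its \emph{dimension} is $\kappa=\dim(\ker H_X/\row H_Z)$, which we assume to be positive. Its \emph{distances} $d_X$ and $d_Z$ are the least Hamming weights of vectors in $\ker H_Z-\row H_X$ and $\ker H_X-\row H_Z$, respectively. The proof below uses the cleaning argument of Bravyi and Terhal \cite{bt09}.

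\begin{corollary}
\label{css}
For each $t\geq2$, there are $\alpha,K>0$ such that, if the vector matroid of $H_Z$ has no $M(K_t)$-minor, then
\[
(\kappa+d_Z-1)\,d_X^{\,\alpha}\leq Kn.
\]
\end{corollary}

\begin{proof}
Let $c$ be given by Theorem \ref{gw}, and put $\alpha=\alpha(c)$ and $K=65c^2$. For a basis $B$ of the vector matroid of $H_Z$, let $Y$ be the set of elements outside $B$ whose fundamental circuits have at least $d_X$ elements. By \eqref{eq:tail} with unit lengths, we may choose $B$ so that $|Y|\leq Knd_X^{-\alpha}$.

Each coset in $\ker H_X/\row H_Z$ has a unique representative $z$ that vanishes on $B$. If $e\notin B\cup Y$, then the characteristic vector of the fundamental circuit of $e$ is in $\ker H_Z$ and has weight less than $d_X$. So it is in $\row H_X$ and is orthogonal to $z$. This implies that $z_e=0$. Thus, the representatives form a $\kappa$-dimensional linear code supported on $Y$, with minimum distance at least $d_Z$. The Singleton bound gives $|Y|\geq\kappa+d_Z-1$.
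\end{proof}

\end{document}
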